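# A Universal Square-Root Law for Critical Random Heaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study heaps of pieces whose dependence graph is an infinite Cayley graph. Homogeneous Bernoulli measures exist up to a critical parameter, which is the radius of convergence of the generating series of pyramids. We prove that this series is finite at the critical point and has a square-root singularity there. This holds for every finite-range dependence relation on $\mathbb Z^d$ with $d\ge19$. It also holds for every Cayley graph whose growth degree exceeds an absolute constant, in particular for all groups of superpolynomial growth. Equivalently, on all these graphs the singularity of the hard-core gas at negative activity has its predicted mean-field exponent. The proof uses no small parameter.

## 1. Introduction

A heap records an execution of a system in which actions on disjoint resources commute [7, 25]. Abbes and Mairesse [2] constructed the memoryless laws on infinite heaps, called Bernoulli measures, and Abbes [1] proved a Law of large numbers for them. His alphabet is finite. His proof cuts a heap at the first occurrence of a given piece, and relies on the resulting sub-heap having finite mean size.

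It is natural to ask what becomes of this picture on an infinite homogeneous network. Let the pieces be the vertices of a Cayley graph, two pieces commuting unless they are adjacent. The answer is governed by the series
$$\rho(p)=\sum_{n\ge1}a_np^n,$$
where $a_n$ counts the *pyramids* of size $n$, that is, the heaps with a single, prescribed minimal piece. Let $p_c$ be its radius of convergence.

This series is also central in other subjects. The number $p_c$ is Shearer's threshold for the Lovász local lemma, and $-\rho(p)$ is the density of the hard-core gas at activity $-p$ [22, 23]. On bipartite graphs, a change of variable turns $\rho$ into the series of directed animals [8, 25].

The singularity at $p_c$ has long been predicted to depend only on the dimension, and to belong to the class of the Yang–Lee edge [6, 16, 20, 21]. Above six dimensions it should be a square root, whatever the lattice [10]. Exact solutions are available on trees and for special models in dimensions one and two; see [8, 23], and [5] for the related branched polymers.

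For models without reflection positivity, mean-field behaviour on $\mathbb Z^d$ is usually proved by the lace expansion [11, 13], or by the recent method of [9]. Both need a small parameter, so they treat particular families of lattices. For percolation on non-amenable graphs, a non-perturbative result has recently been obtained in [19].

In this paper we prove that
$$\rho(p_c)<\infty,\qquad \rho(p_c)-\rho(p)\asymp(p_c-p)^{1/2}$$
for **every** finite-range dependence graph on $\mathbb Z^d$ with $d\ge19$. We prove the same for **every** Cayley graph of **every** finitely generated group, except those of polynomial growth of degree below an absolute constant. On such networks no homogeneous Bernoulli measure lets a piece occur infinitely often, and the size of the critical first hitting time has a tail of order $n^{-1/2}$. We do not reach the predicted range $d\ge7$, and our estimates hold up to multiplicative constants.

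The proof has three ingredients.

1. We bound the three-point function of heaps by two-point functions. This is an analogue of Gladkov's inequality for percolation [12]. Our proof is different: it uses a recursion of the kind introduced by Weitz [26], in the continuous form of Michelen and Perkins [18].
2. We cut a heap along the future of a piece, which produces an exact factorization, in the spirit of the Strong Bernoulli property of [1]. Counting these cuts, and using only that a variance is non-negative, gives a quadratic inequality for the two-point function.
3. If the two-point function decayed slowly, this inequality would make its level sets behave like subgroups. We exclude this by the Riesz rearrangement inequality on $\mathbb Z^d$, and by the structure theory of approximate groups [4, 24] in general.

Section 2 treats an example by hand, and Section 3 collects the background. Section 4 proves the three-point inequality, from which Section 5 derives a criterion for the square-root law. Section 6 counts cuts. Section 7 states and proves the main theorem.

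## 2. Critical Heaps on an Example

Let the dependence graph be the regular tree of degree $\Delta\ge2$. The following computation is classical [23].

Let $r$ be the generating series of pyramids in which the base piece occurs only once. Let $u$ be the same series when one given neighbour of the base is forbidden. Above the base, each available branch of the tree carries a sequence of pyramids of the second kind, and distinct branches commute. Hence
$$u=\frac p{(1-u)^{\Delta-1}},\qquad r=\frac p{(1-u)^\Delta}=\frac u{1-u},\qquad \rho=\frac r{1-r}=\frac u{1-2u}.$$
The function $p=u(1-u)^{\Delta-1}$ has a non-degenerate maximum at $u=1/\Delta$, with value $p_c$.

If $\Delta=2$, the graph is a line and $\rho(p_c)=\infty$. If $\Delta\ge3$, then $\rho(p_c)=1/(\Delta-2)$ and $\rho(p_c)-\rho(p)\asymp(p_c-p)^{1/2}$. Some hypothesis on the growth of the graph is therefore necessary. On a graph with cycles the branches interact, and this computation is no longer available.

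## 3. Heap Monoids and Bernoulli Measures

### 3.1 Heaps over a Cayley Graph

Let $\Gamma$ be an infinite group with identity $e$, and let $S\not\ni e$ be a finite symmetric generating set. Write $|x|$ for the word length of $x\in\Gamma$, and put $D(x)=\{x\}\cup xS$. Two *pieces* $x,z\in\Gamma$ are *independent* if $z\notin D(x)$. The heap monoid $\mathcal M$ is generated by the pieces, subject to the commutation of independent pieces.

A heap is partially ordered as a set of occurrences of pieces [25]. Its *content* $N=(N_x)_{x\in\Gamma}$ counts the occurrences of each piece, and $n=\sum_xN_x$ is its size. A *pyramid of base $x$* is a heap with exactly one minimal occurrence, labelled $x$.

Given weights $q=(q_x)$, a heap of content $N$ has weight $q^N=\prod_x q_x^{N_x}$. Let $F$ be the total weight of all heaps, and $\rho_x$ that of the pyramids of base $x$. We use the Cartier–Foata identity [7]:
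$$F=1/Z,\qquad Z=\sum_I(-1)^{|I|}\prod_{x\in I}q_x,$$
where $I$ ranges over finite sets of pairwise independent pieces. For constant weights $q\equiv p$ we have $\rho_x=\rho(p)$, and $0<p_c\le1$ [22].

### 3.2 Cuts. The Cluster Measure

**Lemma 3.1.** *Let $I$ be a non-empty finite set of pairwise independent pieces. Concatenation $(y,f)\mapsto y\cdot f$ is a bijection from pairs of heaps in which the minimal occurrences of $f$ are labelled by $I$, onto heaps with a marked antichain labelled by $I$. If $y$ is non-empty, then $y\cdot f$ is a pyramid of base $o$ if and only if $y$ is a pyramid of base $o$ that meets $D(x)$ for every $x\in I$.*

*Proof.* One recovers $f$ as the set of occurrences lying weakly above the antichain. The minimal occurrences of $y\cdot f$ are those of $y$, together with those of $f$ that are independent of all of $y$. ∎

Put $\partial_x=q_x\,\partial/\partial q_x$. The lemma gives $\partial_xF=F\rho_x$. Write $\log F=\sum_N\nu_Nq^N$. Then $N_x\nu_N$ is the number of pyramids of base $x$ and content $N$, so $\nu_N\ge0$. The *cluster measure* is
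$$\nu(f)=\sum_N\nu_Nq^Nf(N).$$
It is carried by contents with connected support. We have $\rho_x=\nu(N_x)$, and we define
$$G(a,b)=\nu(N_aN_b),\qquad\kappa(a,b,c)=\nu(N_aN_bN_c).$$

We evaluate these series at weights $q\in(0,p]^\Gamma$ with $p<p_c$. There all moments $\nu(N_xn^j)$ are finite, and termwise differentiation is justified.

Let $[B]$ be the indicator that $N_x>0$ for some $x\in B$. Let $Z^B$ be obtained from $Z$ by setting the weights in $B$ to zero, so that $Z^B/Z=\exp\nu([B])$. From $Z=Z^{\{x\}}-q_xZ^{D(x)}$ we get
$$\rho_x=q_x\,e^{\nu([D(x)])},\qquad 1+\rho_x=e^{\nu([\{x\}])}.\tag{1}$$
Likewise, the identity $\rho_x\rho_z-G(x,z)=\partial_x\partial_zZ/Z$ gives
$$G(x,z)=\begin{cases}\rho_x+\rho_x^2&\text{if } z=x,\\ \rho_x\rho_z&\text{if } z\in xS,\\ \rho_x\rho_z\,(1-e^{-L(x,z)})&\text{if } z\notin D(x),\end{cases}\tag{2}$$
where $L(x,z)=\nu([D(x)][D(z)])$. Finally, put
$$s_b(a,q)=\partial_b\log\rho_a=\frac{G(a,b)}{\rho_a}=\mathbf 1_{a=b}+\nu(N_b[D(a)]).\tag{3}$$
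This is a power series in $q$ with non-negative coefficients.

### 3.3 Correlation Functions

Unless weights are displayed, they are now constant and equal to $p$. A prime denotes the operator $p\,d/dp$. We put
$$\chi=\rho'=\sum_xG(e,x),\qquad g=G/\rho^2,\qquad k=\kappa/\rho^3.$$
These functions are invariant under left translations. We write $g(x)=g(e,x)=g(x^{-1})$. For a set $B$ and a function $\varphi$, we write $g(B)=\sum_{x\in B}g(x)$ and $g(\varphi)=\sum_x\varphi(x)g(x)$. By (2), $g(e)=1+1/\rho$, while $g=1$ on $S$ and $g\le1$ off $e$.

**Lemma 3.2.** *For all $a,b,c$ one has $g(a,b)\,g(a,c)\le g(e)\,g(b,c)$. Consequently*
$$g(xa)\ge g(e)^{-|a|}g(x),\qquad g(ax)\ge g(e)^{-|a|}g(x).\tag{4}$$

*Proof.* For general weights, put $\ell=\log\bigl(\rho_a/(1+\rho_a)\bigr)$. By (1), $\ell=\log q_a+\nu([D(a)]-[\{a\}])$, so $\partial_b\partial_c\ell\ge0$.

As a function of $\ell$, the quantity $\nu([\{a\}])=-\log(1-e^\ell)$ has first derivative $\rho_a$ and second derivative $\rho_a(1+\rho_a)$. Therefore
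$$G(b,c)\ge\partial_b\partial_c\,\nu([\{a\}])\ge\rho_a(1+\rho_a)\,\partial_b\ell\,\partial_c\ell=\frac{G(a,b)G(a,c)}{\rho_a(1+\rho_a)}.$$
This is the first claim. Inequality (4) follows by induction on $|a|$, since $g=1$ on $S$. ∎

### 3.4 Bernoulli Measures. First Hitting Times

Write $y\le h$ if $y$ is a left divisor of $h$. A *generalized heap* $\xi$ is a non-empty, directed, downward closed subset of $(\mathcal M,\le)$, and we write $h\le\xi$ for $h\in\xi$. Two heaps with a common upper bound have a least one, so generalized heaps form a compact subset of $\{0,1\}^{\mathcal M}$.

A *Bernoulli measure of parameter $p$* is a law on generalized heaps such that $\mathbb P(h\le\xi)=p^{|h|}$ for all $h$, where $|h|$ is the size of $h$. As in [1], the *first hitting time* $V$ of $e$ is the least $h\le\xi$ containing $e$, if there is one.

**Proposition 3.3.** *A Bernoulli measure of parameter $p>0$ exists if and only if $p\le p_c$. Under it, the expected number of occurrences of $e$ is $\rho(p)$. The probability that $V$ exists and has size $n$ is the term of degree $n$ in $r(p)=\rho(p)/(1+\rho(p))$.*

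*Proof.* The first claim is a form of Shearer's theorem [22, 23]. A subscript $\Lambda$ restricts the pieces to a finite set $\Lambda\ni e$.

If $p<p_c$, then $\log F_\Lambda(p)\le|\Lambda|\rho(p)<\infty$. The law $Z_\Lambda(p)p^{|h|}$ has the required property for heaps over $\Lambda$. Weak limits give existence for $p\le p_c$.

Conversely, given a Bernoulli measure, let $J$ be the number of pieces $a\in\Lambda$ with $a\le\xi$. For $0\le t<1$ we have $Z_\Lambda(tp)=\mathbb E(1-t)^J>0$. By Pringsheim's theorem, $F_\Lambda$ converges on $[0,p)$, so $r_\Lambda<1$ there. The series $r_\Lambda$ has non-negative coefficients by (1), and no constant term. Hence $r_\Lambda(tp)\le t$ and $\rho(tp)\le t/(1-t)$, which gives $p\le p_c$.

Taking the past of an occurrence identifies the occurrences of $e$ with the upside-down pyramids $h\le\xi$ whose top is labelled $e$. The values of $V$ are those containing $e$ only once, and for them $\{V=h\}=\{h\le\xi\}$. Cutting a pyramid at the second occurrence of $e$ shows that their series $r$ satisfies $\rho=r+r\rho$. ∎

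We call the monoid *recurrent* if $\rho(p_c)=\infty$, and *transient* otherwise.

## 4. A Three-Point Inequality

### 4.1 A Renewal Operator

Fix $p<p_c$. A *state* is a pair $(a,q)$ with $a\in\Gamma$ and $q\in(0,p]^\Gamma$. Given a state, let $q^t$ be obtained from $q$ by multiplying the weights in $D(a)$ by $t$. For a non-negative function $f$ of the state, define
$$Kf(a,q)=\int_0^1\sum_{u\in D(a)}\rho_u(q^t)\,f(u,q^t)\,\frac{dt}t,\qquad R=\sum_{j\ge0}K^j.$$
Put $w_{bc}(a,q)=\kappa(a,b,c)/\rho_a$, evaluated at $q$.

**Lemma 4.1.** *One has $s_b=\mathbf 1_{a=b}+Ks_b$ and $w_{bc}=s_bs_c+Kw_{bc}$. Moreover $s_b=R\mathbf 1_{a=b}$ and $w_{bc}=R(s_bs_c)$.*

*Proof.* The integrand of $Ks_b$ is $\frac d{dt}\rho_b(q^t)$, and that of $Kw_{bc}$ is $\frac d{dt}G_{q^t}(b,c)$. Hence
$$Ks_b=\nu(N_b[D(a)]),\qquad Kw_{bc}=\nu(N_bN_c[D(a)])=\partial_cs_b=w_{bc}-s_bs_c.$$
Now iterate. The remainders $K^js_b$ and $K^jw_{bc}$ are dominated coefficientwise by the convergent series $s_b$ and $w_{bc}$. They have no term of degree below $j$, so they tend to zero. ∎

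### 4.2 The Inequality

**Theorem 4.2.** *For $\lambda>0$ and all $a,b,c$,*
$$k(a,b,c)\le\sqrt{(4+\lambda)\,g(a,b)g(a,c)g(b,c)}+\rho^{-2}R\bigl[(s_bs_c-\lambda G(b,c))_+\bigr](a,p),\tag{5}$$
*where $G(b,c)$ is evaluated at the constant weight $p$. In particular,*
$$k(a,b,c)^2\le(5+1/\rho)\,g(a,b)\,g(a,c)\,g(b,c).\tag{6}$$

*Proof.* Fix $b,c$ and put $A=\lambda G(b,c)$. At a state $(a,q)$, put
$$\sigma=\sqrt{s_bs_c},\qquad E=G_q(b,c)+A/4.$$
By Cauchy–Schwarz and Lemma 4.1, $K\sigma\le\sqrt{Ks_b\,Ks_c}\le\sigma$.

Define $f_0=0$ and $f_{j+1}=\min(\sigma^2,A)+Kf_j$. Then $f_j\le w_{bc}$. We show by induction that
$$f_j\le2\sigma\sqrt E\quad\text{at every state.}\tag{7}$$

Assume (7) for $j$ and fix a state. Let $\eta(t)$ and $\omega(t)$ be the integrands of $Kf_j$ and $K\sigma$, and put $I(t)=\int_t^1\eta$. Since $f_j\le w_{bc}$,
$$I(t)\le G_q(b,c)-G_{q^t}(b,c).$$
So the value of $E$ at $q^t$ is at most $E-I(t)$, and the induction hypothesis gives $\eta(t)\le2\omega(t)\sqrt{E-I(t)}$. This says that $\frac d{dt}\sqrt{E-I(t)}\le\omega(t)$. Integrating,
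$$\sqrt E-\sqrt{E-I(0)}\le\sigma.$$

If $\sigma\le\sqrt E$, this gives $I(0)+\sigma^2\le2\sigma\sqrt E$, which proves (7) for $j+1$.

If $\sigma>\sqrt E$, put $\mu=\min(\sigma,\sqrt A)$. Since $I(0)\le G_q(b,c)$, we have $f_{j+1}\le E-A/4+\mu^2$.

- When $\mu\le\sqrt E$, this is at most $2E\le2\sigma\sqrt E$.
- Otherwise $0<\mu-\sqrt E\le\sqrt A/2$, because $E\ge A/4$. Squaring gives $E-A/4+\mu^2\le2\mu\sqrt E\le2\sigma\sqrt E$.

This completes the induction. By Lemma 4.1, $w_{bc}=\lim_jf_j+R(\sigma^2-A)_+$. Evaluating at constant weights and dividing by $\rho^2$ gives (5).

By (3), $s_b(u,q)\le\rho\,g(u,b)$ at every state. Lemma 3.2 then gives $s_bs_c\le(1+1/\rho)G(b,c)$. For $\lambda=1+1/\rho$ the last term of (5) vanishes, and (6) follows. ∎

Put
$$\bar k(x,z)=\frac1{g(\Gamma)}\sum_ok(o,x,z).$$
By Cauchy–Schwarz, $\sum_o\sqrt{g(o,x)g(o,z)}\le g(\Gamma)$. Hence
$$\bar k(x,z)\le\sqrt{(5+1/\rho)\,g(x,z)}.\tag{8}$$

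### 4.3 The Error Term

The constant in (6) depends on $S$. To obtain a threshold on the dimension that does not, we use (5) and bound its last term on average. Define
$$\mathcal E(a;b,c)=\rho^{-2}R\bigl[s_bs_c\,\mathbf 1\{s_bs_c>\lambda G(b,c),\ s_c\le s_b\}\bigr](a,p).$$
The last term of (5) is at most $\mathcal E(a;b,c)+\mathcal E(a;c,b)$.

**Lemma 4.3.** *Let $0<\lambda\le1$ and $\tau>0$, and put $\Theta(\tau)=\sum_xg(x)\min\bigl(1,g(x)/\sqrt\tau\bigr)$. Then*
$$\sum_{c\,:\,g(b,c)\ge\tau}\sqrt{g(b,c)}\;\mathcal E(a;b,c)\le\frac{2+1/\rho}\lambda\,\Theta(\tau)\,g(a,b).$$

*Proof.* Consider a state $(u,q)$ and a piece $c$ with $g(b,c)\ge\tau$ for which the indicator is non-zero. Then $\sqrt{g(b,c)}\le\sqrt{s_bs_c}/(\rho\sqrt\lambda)$. Using $s_c\le\rho\,g(u,c)$, we also have
$$\sqrt{\frac{s_c}{s_b}}=\frac{s_c}{\sqrt{s_bs_c}}\le\min\Bigl(1,\frac{g(u,c)}{\sqrt{\lambda\tau}}\Bigr).$$
It follows that
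$$\sqrt{g(b,c)}\,s_bs_c\le\frac{s_b^2}{\sqrt\lambda}\cdot\frac{s_c}\rho\sqrt{\frac{s_c}{s_b}}\le\frac{s_b^2}\lambda\,g(u,c)\min\Bigl(1,\frac{g(u,c)}{\sqrt\tau}\Bigr).$$
The sum over $c$ is at most $s_b^2\,\Theta(\tau)/\lambda$. Apply $\rho^{-2}R$. By Lemma 4.1 and (2),
$$\rho^{-2}R(s_b^2)(a,p)=\rho^{-3}\partial_a(\rho_b+\rho_b^2)=(2+1/\rho)\,g(a,b).\qquad∎$$

## 5. A Criterion for the Square-Root Law

From now on $p\in[p_c/2,p_c)$. The letter $C$ denotes constants that may depend on $(\Gamma,S)$ but not on $p$. Since $\rho\ge p$, both $g$ and $1/\rho$ are bounded.

The next two lemmas play the roles of the tree-graph bound and the triangle bound of Aizenman and Newman [3].

**Lemma 5.1.** *One has $\chi'\le\chi^3/\rho^2$, and $\chi\to\infty$ as $p\uparrow p_c$.*

*Proof.* Put $s=\sum_bs_b=R1$ and $\Psi(p)=s(e,p)=\chi/\rho$. Summing Lemma 4.1 over $b$ and $c$ gives
$$\Psi'+\Psi^2=\chi'/\rho=R(s^2)(e,p).$$
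For every $u\in\Gamma$ and $\zeta\in(0,1]^\Gamma$, the series $s(u,p\zeta)$ in the variable $p$ is dominated coefficientwise by $\Psi(p)$. So $R(s^2)(e,p)$ is dominated coefficientwise by $\Psi^2\,R1(e,p)=\Psi^3$. This proves the first claim.

It also shows that each Taylor polynomial $\Psi_j$ of $\Psi$ satisfies $\Psi_j'\le\Psi_j^3$ for all $p>0$. Suppose that $\Psi(p_c)<\infty$. For $p>p_c$ we then get
$$\Psi_j(p)^{-2}\ge\Psi(p_c)^{-2}-2\log(p/p_c),$$
so $\Psi$ converges beyond $p_c$. Then so does $\rho(p)=p\exp\int_0^p(\Psi(t)-1)\,dt/t$, a contradiction. Hence $\chi=\rho\Psi\to\infty$. ∎

**Lemma 5.2.** *One has $\chi^4\le\chi'\sum_xG(e,x)\,G'(e,x)$.*

*Proof.* Put $U_x=N_x(N_x-1)$. By (2), $\nu(U_x)=\rho_x^2$ for all weights. Differentiating this identity gives
$$\nu(U_xN_e)=2\rho_xG(e,x),$$
$$\nu(U_eU_x)=(\partial_x^2-\partial_x)\rho_e^2=2G(e,x)^2+4\rho_e\rho_xG(e,x).$$
For a constant $\gamma$, put $W_x=U_x-2\gamma N_x$ and $W=\sum_xW_x$. At constant weights,
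$$\nu(W_e)=\rho^2-2\gamma\rho,\qquad\nu(W_eW_x)=2G(e,x)^2+4(\rho-\gamma)^2G(e,x).$$
Each application of $p\,d/dp$ inserts a factor $n$ under $\nu$. Differentiate with $\gamma$ fixed, and then set $\gamma=\rho$:
$$\nu(W_en^2)=2\chi^2,\qquad\nu(W_eWn)=4\sum_xG(e,x)G'(e,x).$$

Consider the positive measure $\langle f\rangle=\nu(fN_e/n)$. If $(f_x)$ is a translation-covariant family, invariance of $\nu$ gives
$$\Bigl\langle\sum_xf_x\Bigr\rangle=\sum_x\nu(f_eN_{x^{-1}}/n)=\nu(f_e).$$
Thus $\langle Wn^2\rangle=2\chi^2$, $\langle W^2n\rangle=4\sum_xGG'$ and $\langle n^3\rangle=\chi'$. The claim is the Cauchy–Schwarz inequality $\langle Wn^2\rangle^2\le\langle W^2n\rangle\langle n^3\rangle$. ∎

Put $m(j)=\max\{g(B):|B|=j\}$. For $0<\beta<1/2$, consider the property
$$(\mathrm P_\beta)\qquad m(j)\le Cj^\beta\quad\text{for all }j\ge1\text{ and all }p\in[p_c/2,p_c).$$
In the recurrent case, (4) shows that $g\to1$ pointwise as $p\uparrow p_c$. So $(\mathrm P_\beta)$ then fails for every $\beta$.

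**Proposition 5.3.** *If $(\mathrm P_\beta)$ holds for some $\beta<1/3$, then the monoid is transient, and*
$$\chi(p)\asymp(p_c-p)^{-1/2},\qquad\rho(p_c)-\rho(p)\asymp(p_c-p)^{1/2}.$$

*Proof.* Transience was just observed, so $\rho$ is bounded. The $j$-th largest value of $g$ is at most $Cj^{\beta-1}$. Hence $\sum_xg(x)^{3/2}\le C$.

By (8), $G'(e,x)=\rho\chi\,\bar k(e,x)\le C\chi\sqrt{g(x)}$. Lemma 5.2 therefore gives $\chi^3\le C\chi'$. With Lemma 5.1, we see that $-(\chi^{-2})'$ lies between two positive constants, and that $\chi^{-2}\to0$ at $p_c$. One integration gives the estimate of $\chi$, and a second gives that of $\rho$. ∎

## 6. Counting Cuts

### 6.1 First and Second Moments

Choose a pyramid $h$, with arbitrary base, together with a marked occurrence of $e$. Give this pair probability $p^{|h|}/\chi$. This is a probability law because $\sum_oG(o,e)=\chi$. In this section $\mathbb E$ denotes its expectation.

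Let $X_x$ be $1/\rho$ times the number of occurrences of $x$ lying weakly below the marked one.

**Proposition 6.1.** *One has $\mathbb EX_x=g(x)$, and*
$$\mathbb E\,X_xX_z\le g(x,z)\bigl(g(x)+g(z)\bigr)+\bar k(x,z)\,k(e,x,z).\tag{9}$$

*Proof.* Cut a pyramid of base $o$ at an occurrence of $x$, as in Lemma 3.1. By (3), the possible lower parts have total weight $G(o,x)/\rho$. The upper part is an arbitrary pyramid of base $x$ carrying the mark, and these have total weight $G(x,e)$. Summing over $o$ and dividing by $\chi\rho$ gives $\mathbb EX_x=g(x)$.

Next consider pairs of occurrences of $x$ and $z$ lying weakly below the mark. If the first lies weakly below the second, we cut twice. The contribution is
$$\frac1{\chi\rho^2}\cdot\frac\chi\rho\cdot\frac{G(x,z)}\rho\cdot G(z,e)=g(x,z)\,g(z).$$
The opposite order contributes $g(x,z)g(x)$.

There remain the incomparable pairs. Then $x$ and $z$ are independent, and we cut along the antichain formed by the pair. Write $L=L(x,z)$. The lower parts of base $o$ have total weight $\nu(N_o[D(x)][D(z)])=\partial_oL$.

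An upper part has exactly two minimal occurrences, labelled $x$ and $z$. Cutting it at the first gives a pyramid of base $z$ avoiding $D(x)$, followed by an arbitrary pyramid of base $x$. By (1), these two factors have weights $\rho_ze^{-L}$ and $\rho_x$. The mark fails to lie above the minimal $x$ exactly when it lies in the first factor. The same holds with $x$ and $z$ exchanged, and the two failures are disjoint. So the upper parts marked above both minima have weight
$$\partial_e(\rho_x\rho_ze^{-L})-\rho_x\,\partial_e(\rho_ze^{-L})-\rho_z\,\partial_e(\rho_xe^{-L})=\rho^2e^{-L}\,\partial_eL.$$
The incomparable pairs thus contribute at most $\chi^{-1}(\partial_eL)\sum_o\partial_oL$.

Finally, $s_o(x,p)\ge\partial_oL$ by (3). Differentiating (2), we get for every $o$
$$\kappa(o,x,z)\ge\rho^2\bigl[(1-e^{-L})\,s_o(x,p)+e^{-L}\partial_oL\bigr]\ge\rho^2\,\partial_oL.$$
So $\partial_oL\le\rho\,k(o,x,z)$. Since $\chi=\rho^2g(\Gamma)$, this gives (9). ∎

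### 6.2 Peaks

Suppose that $(\mathrm P_\beta)$ fails. We select scales in the manner of Pólya peaks. For each $p$, let $v$ maximize $m(j)/j^\beta$ over $j\ge1$; a maximizer exists because $g$ is summable. Choose a set $A$ with $|A|=v$ and $g(A)=m(v)$. Put
$$M=g(A),\qquad t=M/v,\qquad\theta=\beta/(1-\beta)\in(0,1).$$
Along some sequence $p\uparrow p_c$ we have $M/v^\beta\to\infty$. We call it a *sequence of $\beta$-peaks*, and take limits along it. Both $M$ and $v$ tend to infinity, and
$$m(j)\le M(j/v)^\beta\quad\text{for all }j.\tag{10}$$
Applying (10) to a level set gives, for every $u>0$,
$$|\{g\ge ut\}|\le u^{-1-\theta}v,\qquad g(\{g\ge ut\})\le u^{-\theta}M.\tag{11}$$

In the transient case, $g$ converges pointwise to its value $g_c$ at $p_c$, and $g\le Cg_c$. Lemma 5.1 gives $g_c(\Gamma)=\infty$. On the other hand, $g_c$ tends to zero at infinity. Indeed, supports are connected, so
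$$G(e,x)^2\le\nu(N_e^2)\;\nu(N_e^2\,\mathbf 1_{n>|x|}),$$
and $\nu(N_e^2)=\rho+\rho^2$ is finite at $p_c$. In particular, $t\to0$ in the transient case.

### 6.3 A Quadratic Inequality

For $\varphi\ge0$, put
$$Q(\varphi)=\sum_{x,z}\varphi(x)\varphi(z)\,g(x)\,g(x,z).$$

**Proposition 6.2.** *Put $C_*=7$ in the recurrent case and $C_*=6$ in the transient case. Along a sequence of peaks, uniformly over finitely supported $\varphi$ with $0\le\varphi\le1$ and $\sum\varphi\le v$,*
$$g(\varphi)^2\le C_*\,Q(\varphi)+o(M^2).$$

*Proof.* Every translate of $\varphi$ has $g$-mass at most $M$. So $g(\varphi)\le M$ and $Q(\varphi)\le M^2$. The variance of $\sum_x\varphi(x)X_x$ is non-negative, so (9) gives
$$g(\varphi)^2\le2Q(\varphi)+\sum_{x,z}\varphi(x)\varphi(z)\,\bar k(x,z)\,k(e,x,z).\tag{12}$$
By the arithmetic–geometric mean inequality,
$$\sum_{x,z}\varphi(x)\varphi(z)\,g(x,z)\sqrt{g(x)g(z)}\le Q(\varphi).$$
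Hence, by (6) and (8), the last sum in (12) is at most $(5+1/\rho)Q(\varphi)$. This settles the recurrent case.

In the transient case, fix $\lambda\in(0,1]$ and put $\tau=t^{3/2}$. By (11),
$$\Theta(\tau)=\tau^{-1/2}\int_0^{\sqrt\tau}g(\{g\ge u\})\,du\le\frac{t^{\theta/4}}{1-\theta}\,M=o(M).$$
By (6) and (8), the pairs with $g(x,z)<\tau$ contribute at most
$$C\tau\Bigl(\sum\varphi\sqrt g\Bigr)^2\le C\tau vM=C\sqrt t\,M^2.$$

For the other pairs, put $\bar{\mathcal E}(x,z)=g(\Gamma)^{-1}\sum_o\mathcal E(o;x,z)$. Apply (5) to $\bar k$. Then bound $k$ by (5) in the main term and by (6) in the error term. This gives
$$\begin{aligned}\bar k(x,z)\,k(e,x,z)\le{}&(4+\lambda)\,g(x,z)\sqrt{g(x)g(z)}\\&+C\sqrt{g(x,z)}\,\bigl(\mathcal E(e;x,z)+\mathcal E(e;z,x)\bigr)\\&+C\sqrt{g(x,z)}\,\bigl(\bar{\mathcal E}(x,z)+\bar{\mathcal E}(z,x)\bigr)\bigl(g(x)+g(z)\bigr).\end{aligned}$$
The first line contributes at most $(4+\lambda)Q(\varphi)$. By Lemma 4.3, the second contributes at most $C\lambda^{-1}\Theta(\tau)M$.

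The same bound holds for the third line. Indeed, by Lemma 4.3 the kernel $\sqrt{g(x,z)}\,\bar{\mathcal E}(x,z)\mathbf 1_{g(x,z)\ge\tau}$ has row sums at most $C\lambda^{-1}\Theta(\tau)$. It depends only on $x^{-1}z$, so its column sums equal its row sums.

Thus $g(\varphi)^2\le6Q(\varphi)+\lambda M^2+o(M^2)$, and $\lambda$ is arbitrary. ∎

### 6.4 Almost Invariance of Peaks

The quadratic inequality alone would allow the peaks to concentrate near a subgroup of low dimension. The next result rules this out.

**Proposition 6.3.** *Let $B\ni e$ be a finite set and let $\varepsilon>0$. Far enough along a sequence of peaks, there exists $z\in\Gamma$ such that*
$$g(a^{-1}z^{-1}A)\ge(1-\varepsilon)M\quad\text{for all }a\in B.$$

*Proof.* In the recurrent case $g(e)\to1$, so $z=e$ works by (4). Assume transience.

For a non-zero, finitely supported $\varphi\ge0$, define
$$Y_\varphi=\frac{\sum_x\varphi(x)X_x}{g(\varphi)},\qquad H_\varphi(x)=\frac{\sum_zg(x,z)\varphi(z)}{g(\varphi)},\qquad\mu_\varphi(x)=\frac{\varphi(x)g(x)}{g(\varphi)}.$$
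Then $\mathbb EY_\varphi=1$, and $\mu_\varphi$ is a probability on $\Gamma$. From (6), (8), (9) and the boundedness of $g$,
$$\mathbb EY_\varphi^2\le C\mu_\varphi(H_\varphi),\qquad\mathbb E\,Y_\varphi Y_\psi\le\mu_\varphi(H_\psi)+\delta(\varphi,\psi),\tag{13}$$
where
$$\delta(\varphi,\psi)=\frac C{g(\varphi)g(\psi)}\sum_{x,z}\varphi(x)\psi(z)\,g(x,z)\sqrt{g(z)}.$$
For fixed $\varphi$, inequality (4) gives $\delta(\varphi,\psi)\le C_\varphi\sum\psi g^{3/2}\big/\sum\psi g$. Since $g$ tends to zero at infinity uniformly in $p$,
$$\delta(\varphi,\psi)\to0\quad\text{as }g(\psi)\to\infty\text{ with }\psi\le|B|,\text{ uniformly in }p.\tag{14}$$

*Step 1: a concentrated variable.* Fix an integer $J$. Given integers $n_1,\dots,n_J$, let $A_j$ maximize
$$\sum_{z\in A_j}\sum_{a\in B}g_c(za)$$
among sets of size $n_j$. Put $\varphi_j=\sum_{a\in B}\mathbf 1_{A_ja}$.

Comparing $A_j$ with its left translates shows that $H_{\varphi_j}\le1$ at $p=p_c$. Moreover $g_c(\varphi_j)\to\infty$ as $n_j\to\infty$, because $g_c(\Gamma)=\infty$.

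The right-hand sides of (13) are finite sums, continuous at $p_c$. By (14), we can therefore choose $n_1,\dots,n_J$ successively so that, for all $p$ close to $p_c$,
$$\mathbb EY_{\varphi_j}^2\le C,\qquad\mathbb E\,Y_{\varphi_i}Y_{\varphi_j}\le1+1/J\quad(i<j).$$
The average $\bar Y$ of the $Y_{\varphi_j}$ then has mean $1$ and variance at most $C/J$, with $C$ independent of $J$.

*Step 2: testing against the peak.* Take $\psi=\mathbf 1_A$. Then $H_\psi(x)=g(x^{-1}A)/M\le1$, so $\mathbb EY_\psi^2\le C$. By Cauchy–Schwarz,
$$\mathbb E\,\bar YY_\psi\ge1-CJ^{-1/2}.$$
Since $g(\psi)=M\to\infty$, (13) and (14) show that eventually $\mu_{\varphi_j}(1-H_\psi)\le CJ^{-1/2}$ for some $j$. Hence, for some $z\in A_j$,
$$\sum_{a\in B}g(za)\bigl(1-H_\psi(za)\bigr)\le CJ^{-1/2}\sum_{a\in B}g(za).$$
All terms are non-negative. By (4), the ratios $g(za)/g(za')$ for $a,a'\in B$ are bounded independently of $z$, $p$ and $J$. If $J$ was chosen large enough, then $1-H_\psi(za)\le\varepsilon$ for all $a\in B$. ∎

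## 7. The Square-Root Law

### 7.1 Statement

**Theorem 7.1.** *There is an absolute constant $d_0$ with the following property. Let $\Gamma$ be an infinite finitely generated group such that either*

1. *$\Gamma=\mathbb Z^d$ with $d\ge19$, or*
2. *$\Gamma$ does not have polynomial growth of degree less than $d_0$.*

*Then, for every finite symmetric generating set $S$, one has $\rho(p_c)<\infty$ and, as $p\uparrow p_c$,*
$$\rho(p_c)-\rho(p)\asymp(p_c-p)^{1/2},\qquad\chi(p)\asymp(p_c-p)^{-1/2}.$$

The implied constants depend on $(\Gamma,S)$. The second case contains all non-amenable groups and all amenable groups of superpolynomial growth. We first record the consequences for random heaps.

**Corollary 7.2.** *Under the same hypotheses, every piece occurs almost surely finitely often under every homogeneous Bernoulli measure. At the parameter $p_c$,*
$$\sum_{j\ge n}a_jp_c^j\asymp n^{-1/2},\qquad\mathbb P(V\text{ exists and }|V|\ge n)\asymp n^{-1/2}.$$

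*Proof.* The first claim follows from Proposition 3.3.

Let $b_j$ be the term of degree $j$ in $\rho(p_c)$, or in $r(p_c)$, and put $T(n)=\sum_{j\ge n}b_j$. In both cases the theorem gives $\sum_jb_j(1-e^{-uj})\asymp\sqrt u$ for $0<u\le1$. Taking $u=1/n$ gives $T(n)\le Cn^{-1/2}$. Taking $u=\delta/n$ gives
$$C^{-1}\sqrt{\delta/n}\le u\sum_{j\le n}T(j)+T(n)\le C\delta n^{-1/2}+T(n).$$
A small fixed $\delta$ yields the lower bound. ∎

### 7.2 Proof for $\mathbb Z^d$

Let $\alpha<d/2$ be a positive even integer. Suppose that there is a sequence of $\beta$-peaks with $\beta=\alpha/d$.

*Smoothing.* Apply Proposition 6.3 to $B=\{0,\dots,\ell-1\}^d$, and put $B^+=\{-1,\dots,\ell\}^d$. Let $\varphi$ and $\psi$ be the averages of $\mathbf 1_{A-z-a}$ over $a\in B$ and over $a\in B^+$ respectively. Both take values in $[0,1]$ and have sum $v$. Moreover $g(\varphi)\ge(1-\varepsilon)M$, and
$$\varphi(x)\le(1+2/\ell)^d\,\psi(x+\zeta)\quad\text{for all }\zeta\in\{-1,0,1\}^d.$$

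Put $f=\varphi g$. Extend $f$, $g$ and $\psi$ to $\mathbb R^d$, making them constant on the unit cubes centred at lattice points. Then
$$Q(\varphi)\le(1+2/\ell)^d\iint f(x)\,g(y)\,\psi(x+y)\,dx\,dy.$$

*Rearrangement.* By the Riesz rearrangement inequality [17, Theorem 3.7], this integral does not decrease when the three functions are replaced by their symmetric decreasing rearrangements $f^*,g^*,\psi^*$.

Let $U$ be the centred ball of volume $v$. Let $g_0$ be the multiple of $|x|^{\alpha-d}$ whose integral over $U$ is $M$, where $|x|$ is now the Euclidean norm. Over the centred ball of volume $u$, the integral of $g_0$ is $M(u/v)^\beta$. The integral of $g^*$ over that ball is the linear interpolation of $m$ at $u$, which is no larger, by (10) and concavity.

Also $f\le g$, $\int f\le M$, $\psi\le1$ and $\int\psi=v$. So over every centred ball, the integrals of $f^*$, $g^*$ and $\psi^*$ are at most those of $g_0\mathbf 1_U$, $g_0$ and $\mathbf 1_U$ respectively.

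A convolution of symmetric decreasing functions is symmetric decreasing, hence a positive mixture of indicators of centred balls. We may therefore make the three replacements one after another. This gives
$$Q(\varphi)\le(1+2/\ell)^d\int_Ug_0\cdot(g_0*\mathbf 1_U)=(1+2/\ell)^d\,I(d,\alpha)\,M^2,$$
where $I(d,\alpha)$ depends only on $d$ and $\alpha$, by scaling. Apply Proposition 6.2, and then let $\varepsilon\to0$ and $\ell\to\infty$. We obtain
$$1\le C_*\,I(d,\alpha).\tag{15}$$

*Computation.* Rescale so that $U$ is the unit ball and $M=1$, and write $\alpha=2j$. On $U$, the potential $P_\alpha=g_0*\mathbf 1_U$ is radial and satisfies
$$P_\alpha(0)=1,\qquad\Delta P_\alpha=-\alpha(d-\alpha)P_{\alpha-2},$$
with the convention $P_0=1$. By induction,
$$P_\alpha(x)=\sum_{i=0}^j(-1)^i\binom ji\,r_i\,|x|^{2i},\qquad r_i=\prod_{l=0}^{i-1}\frac{d-\alpha+2l}{d+2l}.$$
Therefore
$$I(d,\alpha)=\sum_{i=0}^j(-1)^i\binom ji\frac j{j+i}\,r_i=\mathbb E\,(1-B_1B_2)^j,$$
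where $B_1$ and $B_2$ are independent, with laws $\mathrm{Beta}(j,1)$ and $\mathrm{Beta}\bigl(\frac{d-\alpha}2,j\bigr)$. The second law increases stochastically with $d$, so $I(d,\alpha)$ decreases with $d$. For $d=19$,
$$I(19,6)=1-\frac94\cdot\frac{13}{19}+\frac95\cdot\frac{65}{133}-\frac12\cdot\frac{1105}{3059}=\frac{279}{1748}<\frac16,$$
$$I(19,8)=1-\frac{16}5\cdot\frac{11}{19}+4\cdot\frac{143}{399}-\frac{16}7\cdot\frac{715}{3059}+\frac12\cdot\frac{2431}{15295}=0.1261\ldots<\frac17.$$

*Conclusion.* Let $d\ge19$. If the monoid were recurrent, there would be a sequence of $(8/d)$-peaks, contradicting (15) with $C_*=7$. So it is transient, and $C_*=6$. Then (15) excludes a sequence of $(6/d)$-peaks, so $(\mathrm P_{6/d})$ holds. Since $6/d<1/3$, Proposition 5.3 applies. ∎

### 7.3 Proof for General Groups

We use two published results. A *$K$-approximate group* is a finite symmetric set $H\ni e$ such that $H^2$ is covered by $K$ left translates of $H$.

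- **Tao** [24, Theorem 5.4]. Let $A$ be a finite subset of a group, and suppose that $x^{-1}z=x_1^{-1}z_1$ has at least $\delta|A|^3$ solutions in $A^4$. Then some translate of a $K$-approximate group contains at least $|A|/K$ points of $A$, where $K$ depends only on $\delta$.
- **Breuillard, Green and Tao** [4, Theorem 1.6]. Every $K$-approximate group is covered by $O_K(1)$ left cosets of a subgroup $\Gamma_0$. This subgroup has a finite normal subgroup with nilpotent quotient, and the number of generators and the step of the quotient are $O_K(1)$.

A right translate of an approximate group is a left translate of a conjugate one, so the side is immaterial in the first statement.

Take $\beta=1/4$, so that $\theta=1/3$, and suppose that $(\mathrm P_\beta)$ fails. We show that $\Gamma$ then has polynomial growth of absolutely bounded degree. By Proposition 5.3, this proves the theorem.

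*The peaks have large multiplicative energy.* Proposition 6.2 gives, eventually,
$$\sum_{x,z\in A}g(x)\,g(x,z)\ge M^2/8.$$
Let $u>1$. By (11), the pairs with $g(x)\ge ut$ or $g(x,z)\ge ut$ contribute at most $2u^{-1/3}M^2$. The pairs with $g(x,z)<t/u$ contribute at most $M^2/u$. Fix an absolute constant $u$ for which these bounds add up to at most $M^2/16$.

Each remaining term is at most $u^2t^2$. So at least $v^2/(16u^2)$ pairs $(x,z)\in A^2$ satisfy $x^{-1}z\in\{g\ge t/u\}$. By (11), this level set has at most $u^{4/3}v$ elements. By Cauchy–Schwarz, the hypothesis of Tao's theorem holds with an absolute $\delta>0$.

The two cited results now give absolute constants $c\in(0,1)$ and $d_0$, a subgroup $\Gamma_0$ of polynomial growth of degree less than $d_0$, and a left coset $X$ of $\Gamma_0$ such that
$$|A\cap X|\ge cv.$$
The bound on the degree holds because the nilpotent quotient of $\Gamma_0$ is a quotient of a fixed free nilpotent group.

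*The subgroup has finite index.* Put $\varepsilon=\frac12\bigl(1-(1-c)^{1/4}\bigr)$, and choose $\ell$ with $\varepsilon\ell>\ell^{1/4}$. Apply Proposition 6.3 to the ball $B$ of radius $\ell$ in $\Gamma$. By (10), every translate of $A\setminus X$ has $g$-mass at most $(1-c)^{1/4}M=(1-2\varepsilon)M$. Hence
$$g\bigl(a^{-1}z^{-1}(A\cap X)\bigr)\ge\varepsilon M\quad\text{for all }a\in B.$$

Suppose that $\Gamma_0$ has infinite index. The Schreier graph of $\Gamma/\Gamma_0$ is then infinite and connected. So there are $\ell$ elements $a\in B$ for which the cosets $a^{-1}z^{-1}X$ are distinct. The corresponding translates of $A\cap X$ are disjoint. Their union has at most $\ell v$ elements and $g$-mass at least $\varepsilon\ell M>\ell^{1/4}M$. This contradicts (10).

Therefore $\Gamma_0$ has finite index, and $\Gamma$ has polynomial growth of degree less than $d_0$. This proves Theorem 7.1. ∎

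### 7.4 Remarks

By Gromov's theorem [14], the groups not covered by Theorem 7.1 are all virtually nilpotent. We have not computed $d_0$.

The line graph of $\mathbb Z^d$ is a Cayley graph of $\mathbb Z^d\rtimes\mathbb Z/d\mathbb Z$. So the theorem also applies to heaps of dimers, that is, to the monomer–dimer model [15] at negative activity, in every dimension $d\ge d_0$.

The predicted decay of $g_c$ above six dimensions is $|x|^{2-d}$, which corresponds to $\beta=2/d$. The condition $\beta<1/3$ of Proposition 5.3 thus matches the predicted range $d>6$. The dimensions $7\le d\le18$ are lost in the passage from (9) to (15). They are not settled here, and neither is the pointwise estimate $a_n\sim Cp_c^{-n}n^{-3/2}$.
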